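\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\fA}{{\mathfrak{A}}}
\newcommand{\fS}{{\mathfrak{S}}}
\newcommand{\Aut}{{\operatorname{Aut}}}
\newcommand{\Out}{{\operatorname{Out}}}
\newcommand{\End}{{\operatorname{End}}}
\newcommand{\Irr}{{\operatorname{Irr}}}
\newcommand{\GL}{{\operatorname{GL}}}
\newcommand{\AGL}{{\operatorname{AGL}}}
\newcommand{\GaL}{{\Gamma\mathrm{L}}}
\newcommand{\SL}{{\operatorname{SL}}}
\newcommand{\PGL}{{\operatorname{PGL}}}
\newcommand{\PSL}{{\operatorname{PSL}}}
\newcommand{\PSU}{{\operatorname{PSU}}}
\newcommand{\Sp}{{\operatorname{Sp}}}
\newcommand{\OO}{{\operatorname{O}}}
\let\la=\lambda
\let\ka=\kappa

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
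\newtheorem{thmB}{Theorem}
\newtheorem{corB}[thmB]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Conjugacy classes of linear groups]{On the number of conjugacy classes\\ of a finite linear group}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a finite group $G$ with $O_p(G)=1$ which acts faithfully on a
non-zero finite vector space $V$ of characteristic $p$ has fewer than $|V|$
conjugacy classes. This is best possible. For groups of order prime to $p$ it
is a consequence of the $k(GV)$-theorem. We deduce a strong form of the
Malle--Robinson bound on the number of simple modules for blocks with a
self-centralising normal $p$-subgroup.

\medskip
The main new tool is an elementary inequality for permutation groups. It also
answers a question of Garzoni and Gill on wreath products.
\end{abstract}

\maketitle

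\section{Introduction}

For $p$-solvable groups, Brauer's problem of bounding the number of characters
in a block comes down to the $k(GV)$-theorem \cite{kGV}: if a $p'$-group $G$
acts faithfully on a finite vector space $V\ne0$ of characteristic $p$, then
$k(GV)\le|V|$. Here $k$ denotes the number of conjugacy classes. In particular
$k(G)<|V|$. Malle and Robinson \cite{MR} conjectured that the number $\ell(B)$
of simple modules in a $p$-block $B$ is at most $p^{s(B)}$, where $s(B)$ is the
sectional rank of a defect group, and they derived the $p$-solvable case from
this last inequality. For other groups coprimeness is lost. All one knows about
the linear groups that arise is that they have no non-trivial normal
$p$-subgroup. Our main result says that this is enough.

\begin{thmB}   \label{thm:main}
 Let $V\ne0$ be a finite vector space of characteristic $p$ and $G\le\GL(V)$
 with $O_p(G)=1$. Then $k(G)<|V|$.
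\end{thmB}

The hypothesis holds for all completely reducible groups. It cannot be omitted,
as $\GL_{2m}(p)$ has abelian subgroups of order $p^{m^2}$. Singer cycles and
the groups $\GL_2(q)$ have exactly $|V|-1$ classes.

The study of such bounds without coprimeness goes back to Kov\'acs and Robinson
\cite{KR}. They showed that $k(GV)\le c^n|V|$ for completely reducible
$p$-solvable $G\le\GL_n(p)$, with an absolute constant $c$. Liebeck and Pyber
\cite{LP} proved $k(G)\le|V|^{10}$ for all completely reducible groups, and
Robinson \cite{Ro04} obtained related estimates for $p$-constrained groups.
Within the non-coprime $k(GV)$-problem, Guralnick and Tiep \cite{GT} treated
nearly simple groups, and Guralnick and Mar\'oti \cite{GM} gave linear bounds
for several further classes of groups. We know of no earlier general bound for
$k(G)$ which is linear in $|V|$.

For blocks we obtain the following.

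\begin{corB}   \label{cor:block}
 Let $B$ be a $p$-block of a finite group $G$ with defect group $D\ne1$. If $Q$
 is a normal $p$-subgroup of $G$ with $C_D(Q)\le Q$, then
 $$\ell(B)<|Q:\Phi(Q)|\le p^{s(B)}.$$
\end{corB}

After Fong's reductions this contains \cite[Thm.~2]{MR}. It needs no
solvability assumption, and it replaces the sectional rank of $D$ by the number
of generators of the single subgroup $Q$.

The main obstacle to Theorem~\ref{thm:main} is the imprimitive case. A group
permuting $m$ subspaces may induce a permutation group with exponentially many
classes, and the sharp bound on each subspace leaves no room for such a factor.
Our second result overcomes this. For a permutation $x$ let $\nu(x)$ be the
product of its cycle lengths.

\begin{thmB}   \label{thm:perm}
 Let $X\le\fS_m$. Then
 $$k(X)\le\frac1{|X|}\sum_{x\in X}\nu(x)^2.$$
 Moreover, $k(A\wr X)\le k(A)^m$ for every finite group $A$ with $k(A)\ge4$.
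\end{thmB}

Garzoni and Gill \cite{GG} asked whether $k(A\wr X)=O(k(A)^m)$ for almost simple
$A$ and transitive $X$. Hung, Mar\'oti and Mart\'inez Madrid \cite{HMM}
confirmed this for semiprimitive $X$. Theorem~\ref{thm:perm} settles it for all
$X$, with constant~$1$.

Finally, we remove $p$-solvability from the theorem of Kov\'acs and Robinson.

\begin{thmB}   \label{thm:affine}
 There is an absolute constant $c$ such that $k(GV)\le c^{n-1}|V|$ for all
 completely reducible $G\le\GL(V)$, where $V=\FF_p^n$ and $n\ge1$.
\end{thmB}

Direct powers of $\AGL_2(p)$, which has $p^2+p-1$ classes, show that an
exponential factor is needed here. We do not determine the best one.

Theorem~\ref{thm:perm} is proved in Section~\ref{sec:perm} and is elementary.
Estimating a class number by a norm of class functions is Kn\"orr's idea
\cite{Kn}. Our induction follows the outline of \cite{KR,LP}, and fixed classes
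of normal subgroups were used for this problem by Keller \cite{Ke}.
Theorem~\ref{thm:main} is proved in Sections~\ref{sec:red}, \ref{sec:prim}
and~\ref{sec:simple}, Corollary~\ref{cor:block} in Section~\ref{sec:blocks}, and
Theorem~\ref{thm:affine} in Section~\ref{sec:affine}. These proofs use the
classification of finite simple groups, but not the $k(GV)$-theorem.

\section{Proof of the bound for permutation groups}   \label{sec:perm}

We use throughout Gallagher's inequalities \cite{Ga}: for $M\lhd G$,
\begin{equation}   \label{eq:Gal}
 k(G)\le\sum_{\mu\in\Irr(M)/G}k(G_\mu/M)\qquad\text{and}\qquad
 k(G)\le k(M)\,k(G/M).
\end{equation}
The first is an equality if $G/M$ is cyclic.

\begin{proof}[Proof of Theorem~\ref{thm:perm}]
Let $\la$ be a partition of $m$ with $m_i$ parts equal to $i$. Write
$\nu_\la$ for the product of its parts, $1_\la$ for the indicator function of
the permutations of cycle type $\la$, and $\pi_\la$ for the permutation
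character of $\fS_m$ on the cosets of the Young subgroup $\fS_\la$. The
$\pi_\la$ form a basis of the lattice of generalised characters of $\fS_m$.
Moreover $\pi_\mu$ vanishes on the class $\la$ unless $\la$ refines $\mu$, and
$\pi_\la$ takes the value $\prod_im_i!$ there.

Let $\chi\in\Irr(X)$ and write $\chi^{\fS_m}=\sum_\mu a_\mu\pi_\mu$ with integers
$a_\mu$. Choose $\la$ with $a_\la\ne0$ and with as few parts as possible. Then
$\chi^{\fS_m}$ takes the value $a_\la\prod_im_i!$ on the class $\la$, whose
centraliser order is $\nu_\la\prod_im_i!$. Frobenius reciprocity gives
$\langle\chi,1_\la\rangle_X=a_\la/\nu_\la$. So every $\chi\in\Irr(X)$ satisfies
$\sum_\la\nu_\la^2|\langle\chi,1_\la\rangle_X|^2\ge1$. Summing over $\chi$ we
get
$$k(X)\le\sum_\la\nu_\la^2\,\langle1_\la,1_\la\rangle_X
  =\frac1{|X|}\sum_{x\in X}\nu(x)^2.$$

Now let $X$ act on a finite set $\Omega$. Applying the inequality just proved
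to all point stabilisers yields
\begin{equation}   \label{eq:Omega}
 \sum_{\omega\in\Omega/X}k(X_\omega)\le\frac1{|X|}\sum_{x\in X}|\Omega^x|\,\nu(x)^2.
\end{equation}
For $\Omega=\Irr(A^m)$ the left hand side bounds $k(A\wr X)$, by
\eqref{eq:Gal}. An $n$-cycle of $x$ contributes the factor $k(A)n^2$ to
$|\Omega^x|\nu(x)^2$, and $k(A)n^2\le k(A)^n$ for all $n\ge1$ when $k(A)\ge4$.
\end{proof}

For cyclic groups there is a sharper statement.

\begin{lem}   \label{lem:cyc}
 Let a finite cyclic group $E$ act on a finite set $\Omega$. If for all $j$
 each element of order $j$ fixes at most $c/(2^j-1)$ points, then
 $\sum_{\omega\in\Omega/E}|E_\omega|\le c$.
\end{lem}

\begin{proof}
The sum equals $|E|^{-1}\sum_{x,y\in E}|\Omega^{\langle x,y\rangle}|$. The
subgroup of order $j$ is generated by $\varphi(j)\psi(j)$ pairs, where
$\psi(j)=j\prod_{l|j}(1+1/l)\le2^j-1$, the product being over primes. The
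claim follows as $\sum_{j\mid|E|}\varphi(j)=|E|$.
\end{proof}

We shall also use Mar\'oti's theorem \cite{Ma} that a permutation group of
degree $m\ge3$ has at most $3^{(m-1)/2}$ classes. Thus for all $m\ge1$ and
$X\le\fS_m$,
\begin{equation}   \label{eq:Mar}
 k(X)<3^{m/2}\qquad\text{and}\qquad k(X)\le2^{m-1}.
\end{equation}

\section{Reduction to the primitive case}   \label{sec:red}

Vector spaces are regarded as spaces over the prime field, and primitive
groups are understood to be irreducible. We use freely that subnormal subgroups
of completely reducible groups are completely reducible.

If $y$ normalises a finite group $M$, let $k_y(M)$ be the number of classes of
$M$ fixed by $y$. This is also the number of $y$-fixed irreducible characters,
and the number of $M$-orbits on the coset $My$. The last description shows that
for every $y$-invariant $M_1\lhd M$,
\begin{equation}   \label{eq:twist}
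 k_y(M)\le k_y(M/M_1)\cdot\max_{y'\in My}k_{y'}(M_1).
\end{equation}
Let $\ka(H)$ be the product of the class numbers of the composition factors of
$H$, counted with multiplicity. Then $k(H)\le\ka(H)\le|H|$.

An \emph{$n$-cycle pair} for $H$ is a pair $(M,y)$ of the following kind:
$M\le H^n$ is a subgroup whose coordinate projections are subnormal in $H$, and
$y\in H\wr\fS_n$ normalises $M$ and maps to an $n$-cycle.

\begin{lem}   \label{lem:cycle}
 Let $(M,y)$ be an $n$-cycle pair for $H$.
 \begin{enumerate}
  \item[\rm(a)] We have $k_y(M)\le\ka(H)$.
  \item[\rm(b)] Let $n=2$, let $H_0$ be the first projection of $M$, and let
   $L=M\cap(H\times1)$, viewed as a normal subgroup of $H_0$. Then
   $k_y(M)\le k(L)\,k(H_0/L)$.
 \end{enumerate}
\end{lem}

\begin{proof}
Let $(H_i)$ be a chief series of $H$, and apply \eqref{eq:twist} to the series
$(M\cap H_i^n)$. This reduces (a) to the following situation: $E$ is a chief
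factor of $H$, and $M\le E^n$ has subnormal projections. If $E$ is abelian then
$k_y(M)\le|C_{E^n}(y)|\le|E|$, since a fixed element is determined by its first
coordinate. If $E=S^t$ with $S$ non-abelian simple, then $M$ is a direct
product of diagonal copies of $S$ with disjoint supports. As $y$ has at most
$t$ orbits on the simple factors of $E^n$, it has at most $t$ orbits on these
copies. So $k_y(M)\le k(S)^t$.

For (b) apply \eqref{eq:twist} to $M_1=L\times L^y$. We have $M/M_1\cong H_0/L$,
and a character of $M_1$ fixed by $y'\in My$ is determined by its first factor.
\end{proof}

Call a primitive group $H\le\GL(V)$ \emph{good} if it satisfies one of:
\begin{enumerate}
 \item[(G1)] every subnormal subgroup of $H$ has at most $|V|/\sqrt3$ classes;
 \item[(G2)] $k(H)<|V|$, and $n^2k_y(M)\le|V|^n$ for all $n$-cycle pairs
  $(M,y)$ with $n\ge2$.
\end{enumerate}
By Lemma~\ref{lem:cycle}(a), condition (G2) holds if
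\begin{equation}   \label{eq:crit}
 k(H)<|V|\qquad\text{and}\qquad4\ka(H)\le|V|^2.
\end{equation}
If we know only that $k(H)<|V|$ and $9\ka(H)\le|V|^3$, it remains to check (G2)
for $n=2$.

\begin{prop}   \label{prop:red}
 Assume that Theorem~\ref{thm:main} holds for all spaces of order less than
 $|V|$, and that all primitive groups on spaces of order at most $|V|$ are
 good. Then Theorem~\ref{thm:main} holds for $V$.
\end{prop}

\begin{proof}
As $O_p(G)=1$, the group $G$ is faithful on the direct sum of the composition
factors of $V$. So we may assume that it is completely reducible. If
$V=V_1\oplus V_2$ with non-zero submodules $V_i$, then
$$k(G)\le k(C_G(V_2))\,k(G/C_G(V_2))<|V_1||V_2|.$$
If $G$ is primitive, then it is good and we are done.

So let $G$ permute the summands of $V=V_1\oplus\cdots\oplus V_m$ transitively,
with $m\ge2$ maximal. The group $H$ induced on $V_1$ by its stabiliser is
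primitive, and $G\le H\wr\fS_m$. Put $M=G\cap H^m$ and $X=G/M$. Every normal
subgroup of $M$ has subnormal projections to $H$. Factoring out one coordinate
at a time shows that $k(M)\le c^m$, where $c$ is the largest class number of a
subnormal subgroup of $H$. By assumption $c<|V_1|$.

If $H$ satisfies (G1), then $k(G)\le c^mk(X)<|V|$ by \eqref{eq:Mar}. Suppose
that $H$ satisfies (G2). By \eqref{eq:Gal} and \eqref{eq:Omega},
\begin{equation}   \label{eq:main}
 k(G)\le\frac1{|X|}\sum_{x\in X}k_x(M)\,\nu(x)^2.
\end{equation}
Fix $x\in X$, with cycles $\Delta_1,\ldots,\Delta_r$ of lengths
$n_1,\ldots,n_r$. Let $M^{(j)}$ be the subgroup of $M$ acting trivially on all
$V_i$ with $i\in\Delta_1\cup\cdots\cup\Delta_j$. These subgroups are normalised
by the coset $x$. The factor $M_j=M^{(j-1)}/M^{(j)}$ embeds in $H^{n_j}$, and
together with the restriction to $\Delta_j$ of any element $y$ of the coset $x$
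it forms an $n_j$-cycle pair. Hence $n_j^2k_y(M_j)\le|V_1|^{n_j}$, by (G2) if
$n_j\ge2$ and as $c<|V_1|$ if $n_j=1$. Now \eqref{eq:twist} gives
$k_x(M)\nu(x)^2\le|V|$. The inequality is strict for $x=1$, so $k(G)<|V|$ by
\eqref{eq:main}.
\end{proof}

Thus Theorem~\ref{thm:main} follows by induction on $|V|$, over all primes at
once, from the next result. It is proved in Sections~\ref{sec:prim}
and~\ref{sec:simple}.

\begin{thm}   \label{thm:good}
 Assume that Theorem~\ref{thm:main} holds for all spaces of order less than
 $|V|$. Then every primitive subgroup $H$ of $\GL(V)$ is good.
\end{thm}

\section{Implications for blocks}   \label{sec:blocks}

The following removes $p$-solvability from the last assertion of
\cite[Lemma~2.1]{MR}.

\begin{cor}   \label{cor:out}
 Let $Q\ne1$ be a finite $p$-group and $Y\le\Out(Q)$. Then
 $k(Y/O_p(Y))<|Q:\Phi(Q)|$. In particular $Y$ has fewer than $|Q:\Phi(Q)|$
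 classes of $p$-regular elements.
\end{cor}

\begin{proof}
The kernel of $Y$ on the direct sum of the composition factors of $Q/\Phi(Q)$
is $O_p(Y)$, so Theorem~\ref{thm:main} applies. The groups $Y$ and $Y/O_p(Y)$
have the same number of $p$-regular classes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:block}]
Let $e$ be a block of $QC_G(Q)$ covered by $B$. By the Fong--Reynolds
correspondence we may assume that $e$ is $G$-stable. Its defect group is then
$D\cap QC_G(Q)=Q$, so it has a unique irreducible Brauer character. By Clifford
theory the simple modules in $B$ correspond to simple modules of a twisted
group algebra of $Y=G/QC_G(Q)\le\Out(Q)$. Their number is at most the number of
$p$-regular classes of $Y$. Now apply Corollary~\ref{cor:out}.
\end{proof}

\begin{rem}
Suppose only that $Q$ is normal and centric in the fusion system of $B$. Every
centric radical subgroup then contains $Q$, so $B$ has as many weights as its
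Brauer correspondent in the normaliser of the subpair at $Q$. Alperin's weight
conjecture, a proof of which has been announced in \cite{OA}, therefore extends
Corollary~\ref{cor:block} to this situation. Nothing else in this paper depends
on \cite{OA}.
\end{rem}

\section{Primitive groups}   \label{sec:prim}

In this section $H$ is as in Theorem~\ref{thm:good}, and $q=p^f$.

\subsection{Semilinear groups}
We use the bounds $k(\GL_d(q))\le q^d-1$ and $k(\SL_d(q))\le2.5q^{d-1}$, see
\cite[Lemma~A.1]{MRo} and \cite[\S3]{FG}.

\begin{prop}   \label{prop:semi}
 If $|V|=q^d$ and $\SL_d(q)\le H\le\GaL_d(q)$ with $d\ge1$, then $H$ is good.
\end{prop}

\begin{proof}
Put $H_1=H\cap\GL_d(q)$. First let $d=1$. An element of order $j$ in $H/H_1$
fixes at most $q^{1/j}-1\le(q-1)/(2^j-1)$ characters of $H_1$. So $k(H)\le q-1$
by Lemma~\ref{lem:cyc}. Since $\ka(H)\le(q-1)f$, condition \eqref{eq:crit}
holds unless $q\in\{4,8\}$ and $H=\GaL_1(q)$. In these two cases
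$9\ka(H)\le q^3$, and we have to show $k_y(M)\le q^2/4$ for $2$-cycle pairs.
Lemma~\ref{lem:cycle}(b) gives $k_y(M)\le q-1$ unless $H_0=H$ and $L=H_1$. Then
$M$ is a Frobenius group with kernel $L\times L$ and complement of order $f$.
Each element of $My$ fixes at most $q-2$ non-trivial characters of the kernel.
By orbit counting, $y$ fixes at most $q-2$ non-linear characters of $M$. So
$k_y(M)\le f+q-2\le q^2/4$.

Now let $d\ge2$. As $\GL_2(2)=\GaL_1(4)$ we may assume $q^d>4$. Let
$E=\Irr(\GL_d(q)/H_1)$ act on $\Irr(\GL_d(q))$ by multiplication. Then
$k(H_1)=\sum_\chi|E_\chi|$, summed over orbit representatives. By Green's
parametrisation, an element of $E$ of order $j$ fixes $k(\GL_{d/j}(q))$
characters if $j$ divides $d$, and none otherwise. Since
$q^{d/j}-1\le(q^d-1)/(2^j-1)$ when $j\mid d$, Lemma~\ref{lem:cyc} gives
$k(H_1)\le q^d-1$.

Let $y\in H$ have order $j\ge2$ modulo $H_1$, and put $q_1=q^{1/j}$. By the
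theory of rational canonical forms, $y$ fixes $k(\GL_d(q_1))$ classes of
$\GL_d(q)$, so this is the number of $\GL_d(q)$-orbits on $\GL_d(q)y$. Each of
these meets $H_1y$ in at most $|C_{\GL_d(q)/H_1}(y)|\le q_1-1$ orbits of $H_1$.
Hence
$$k_y(H_1)\le(q_1-1)(q_1^d-1)\le(q^d-1)/(2^j-1),$$
where we used $3(q_1-1)\le1+q_1^2$ and $2^i(q_1-1)\le q_1^{2i}$ for $i\ge2$.
Another application of Lemma~\ref{lem:cyc} gives $k(H)\le q^d-1$.

If $(d,q)\ne(2,3)$, then
$$\ka(H)\le2.5q^{d-1}(q-1)\gcd(d,q-1)f\le q^{2d}/4,$$
and \eqref{eq:crit} holds. If $(d,q)=(2,3)$, then $9\ka(H)\le432\le9^3$. The
subnormal subgroups $H_0$ are $1$, $C_2$, $C_4$, $Q_8$, $\SL_2(3)$ and possibly
$\GL_2(3)$. They all satisfy $k(L)k(H_0/L)\le15<9^2/4$ for $L\lhd H_0$.
\end{proof}

\subsection{A tensor decomposition}   \label{ssec:tensor}
Let $A$ be a maximal abelian normal subgroup of $H$. It is cyclic and spans a
field. If $C_H(A)=A$, then $H\le\GaL_1(|V|)$ and Proposition~\ref{prop:semi}
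applies. Otherwise take a minimal normal subgroup of $H/A$ inside $C_H(A)/A$.
As is well known (see \cite[\S1]{MW} for the second case), it is the image of
a normal subgroup $N$ of $H$ of one of two types:
\begin{enumerate}
 \item[(I)] $N$ is a central product of $t\ge1$ conjugate quasi-simple groups;
 \item[(II)] $N$ is an extraspecial $r$-group, of exponent $r$ if $r$ is odd, or
  $N=C_4\circ2^{1+2a}$ and $r=2$. Here $r\ne p$ is a prime, and $N/Z(N)$ is a
  chief factor of $H$ of order $r^{2a}$.
\end{enumerate}
If $r^a=2$ we may and do take $N=Q_8$.

The restriction of $V$ to $N$ is a sum of $w$ copies of a simple module $U$. Let
$\End_N(U)=\FF_q$ and $d=\dim_{\FF_q}U\ge2$. Then $V\cong U\otimes_{\FF_q}W$
with $W=\FF_q^w$, and $C=C_H(N)$ is a completely reducible subgroup of
$\GL(W)$. Put
$$X=H/C\le\Aut(N)\qquad\text{and}\qquad\pi=\frac{q^d-1}{q-1}.$$
Since $X$ preserves the isomorphism type of $U$, we have
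$X=\tilde X/\FF_q^\times$ for an irreducible group $\tilde X\le\GL(U)$. If $H_0$
is subnormal in $H$, with image $X_0$ in $X$, the inductive assumption gives
\begin{equation}   \label{eq:H0}
 k(H_0)\le(q^w-1)\,k(X_0).
\end{equation}

Suppose that $d=2$. Then $X\le\fS_4$ with $q\ge3$, or $X\le\fS_5$ with $q\ge4$,
or $N=\SL_2(q)$ with $q\ge7$. Accordingly $k(X_0)$ is at most $5$, $7$ or
$f(q+2)$. In all cases
\begin{equation}   \label{eq:d2}
 k(X_0)\le q^2/\sqrt3\qquad\text{if }d=2.
\end{equation}

\begin{lem}
 If $w\ge2$ then $H$ satisfies {\rm(G1)}.
\end{lem}

\begin{proof}
As $|U|<|V|$, the inductive assumption applies to the preimage of $X_0$ in
$\tilde X$. So $k(X_0)<q^d$ and $k(H_0)<q^{w+d}$. This is at most $|V|/q$
unless $d=w=2$, in which case we use \eqref{eq:d2}.
\end{proof}

From now on $w=1$, so $|V|=q^d$ and $C\le\FF_q^\times$. By \eqref{eq:crit},
$H$ is good if
\begin{equation}   \label{eq:X}
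 k(X)\le\pi\qquad\text{and}\qquad4(q-1)\ka(X)\le q^{2d}.
\end{equation}
Both conditions hold if $\ka(X)\le\pi$.

\subsection{Groups of symplectic type}

\begin{prop}
 If $N$ is of type {\rm(II)}, then $H$ is good.
\end{prop}

\begin{proof}
Here $d=r^a$ and $r$ divides $q-1$. Let $Y\le\GL_{2a}(r)$ be the irreducible
group induced on $N/Z(N)$. The kernel of $X\to Y$ is the group of inner
automorphisms, of order $d^2$, except that it may be twice as large when
$|Z(N)|=4$, which requires $4\mid q-1$. As $d^2<|V|$, subnormal subgroups of $Y$
have fewer than $d^2$ classes. Thus $k(X_0)\le2d^4$, and by \eqref{eq:H0}
condition (G1) holds if $2\sqrt3\,d^4\le q^{d-1}$. This covers all cases except
$d\le4$ and $(d,q)=(8,3)$. The case $(d,q)=(2,3)$ is contained in
Proposition~\ref{prop:semi}. For the others we claim the bounds in
Table~\ref{tab:ext}.

\begin{table}[htbp]
\caption{Normalisers of small groups of symplectic type}   \label{tab:ext}
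\[\begin{array}{|r|ccccc|}
\hline
 d& 2& 3& 4& 4& 8\\
 q& \ge5& \ge4& 3& \ge5& 3\\
\hline
 \pi\ge& 6& 21& 40& 156& 3280\\
 k(X)\le& 5& 14& 36& 88& 2048\\
 \ka(X)\le& 24& 432& 1152& 2304& 64\cdot51840\\
\hline
\end{array}\]
\end{table}

For $d=2$ we have $X\le\fS_4$. In the other cases we apply \eqref{eq:Gal} to
the subgroup $E$ of inner automorphisms.

If $d=3$, then $Y\le\GL_2(3)$ has at most $8$ classes. It has at most two
non-trivial orbits on $\Irr(E)$, with stabilisers inside $\fS_3$. So
$k(X)\le8+2\cdot3$.

If $d=4$, then $Y\le\Sp_4(2)\cong\fS_6$ is irreducible, so its order is
divisible by $5$ or $9$. Hence $\ka(Y)\le72$, and any subgroup of $Y$ of index
at most $2$ has at most four orbits on $\Irr(E)$. Subgroups of $\fS_6$ have at
most $11$ classes. Passing to the subgroup of $X$ centralising $Z(N)$ we get
$k(X)\le2\cdot4\cdot11$. For $q=3$ the group $N$ is extraspecial, and $Y$ lies
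in $\OO_4^+(2)\cong\fS_3\wr\fS_2$ or $\OO_4^-(2)\cong\fS_5$. Their subgroups have
at most $9$ classes, so $k(X)\le4\cdot9$.

If $(d,q)=(8,3)$, then $Y\le\OO_6^\pm(2)$, so $|Y|\le51840$. Summing the numbers
of fixed points on $\Irr(E)$ over the at most $63$ classes of $Y$ gives
$k(X)\le64+62\cdot32$.

The table shows that \eqref{eq:X} holds, except that the second condition may
fail for $(d,q)=(3,4)$ and $(4,3)$. It fails there only if $H$ is the full
normaliser of $N$, a solvable group of order $1296$ or $2304$ respectively. In
both cases $9|H|\le|V|^3$. As $H$ is not metabelian, and a non-abelian group of
order $g$ has at most $5g/8$ classes, we have
$$k(L)\,k(H_0/L)\le\tfrac58|H|\le|V|^2/4$$
for all $L\lhd H_0\le H$. So (G2) holds by Lemma~\ref{lem:cycle}.
\end{proof}

\subsection{Groups with several components}

\begin{prop}
 If $N$ is of type {\rm(I)} with $t\ge2$, then $H$ is good.
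\end{prop}

\begin{proof}
Here $U=U_1\otimes\cdots\otimes U_t$, with absolutely irreducible modules $U_i$
for the components, all of the same dimension $d_1$ and with field of definition
$\FF_q$. So $d=d_1^t$ and $X\le X_1\wr\fS_t$, where $X_1$ is induced by an
irreducible subgroup of $\GL(U_1)$. Let $c$ be the largest class number of a
subnormal subgroup of $X_1$. Then $c<q^{d_1}$ by the inductive assumption, and
$c\le q^2/\sqrt3$ if $d_1=2$, as in \eqref{eq:d2}. By \eqref{eq:Mar} and
\eqref{eq:H0} we have $k(H_0)<2^{t-1}qc^t$. This gives (G1) unless $d_1=t=2$.

In that case $q\ge4$, and $X$ has a normal subgroup $X^+\le\PGL_2(q)\wr\fS_2$ of
index dividing $f$. The group induced on a component by its stabiliser in $X^+$
is $\fA_5$, $\PSL_2(q)$ or $\PGL_2(q)$. Hence $\ka(X)\le2f(q+1)^2$ for even $q$,
and $\ka(X)\le2f(q+5)^2$ for odd $q$. So $\ka(X)\le\pi$ if $q\ge7$. For $q=4,5$
the second condition in \eqref{eq:X} holds. For $q=5$ we have
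$k(X)\le2\cdot7^2\le156$. For $q=4$ the group $X^+$ is $\fA_5^2$ or
$\fA_5\wr\fS_2$, so $k(X)\le2\cdot25\le85$.
\end{proof}

\section{Nearly simple groups}   \label{sec:simple}

It remains to consider the case where $N$ is quasi-simple. If $N=\SL_d(q)$,
then $H$ is good by Proposition~\ref{prop:semi}. So by \eqref{eq:X} the
following estimate completes the proof of Theorem~\ref{thm:good}, and hence of
Theorem~\ref{thm:main}.

\begin{prop}   \label{prop:simple}
 Let $N\le\GL_d(q)$ be quasi-simple and absolutely irreducible, with field of
 definition $\FF_q$, and let $N\ne\SL_d(q)$. Let $X$ be a group of
 automorphisms of $N$ which contains $S=N/Z(N)$ and is induced by a subgroup of
 $\GaL_d(q)$. Then $\ka(X)\le\pi=(q^d-1)/(q-1)$.
\end{prop}

As $\Out(S)$ is solvable,
$$\ka(X)=k(S)\,|X:S|\le\ka_S:=k(S)\,|\Out(S)|.$$
We take class numbers from \cite{Atl,Lu}. If $S$ is of Lie type over $\FF_{q_0}$
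and the underlying algebraic group has rank $r$, then
\begin{equation}   \label{eq:FG}
 k(S)\le27.2\,q_0^r
\end{equation}
by \cite[Thm.~1.1]{FG}. The Suzuki and Ree groups $^2B_2(q_0)$, $^2G_2(q_0)$ and
$^2F_4(q_0)$ have $q_0+3$, $q_0+8$ and $q_0^2+4q_0+17$ classes. For these and
the Tits group $\ka_S\le\pi$ is immediate in every characteristic from the
minimal degrees in \cite[\S\S5.3, 5.4]{KL}, so we exclude them below.

\subsection{Defining characteristic}
Assume that $N$ is a central quotient of $\bG^F$, with $\bG$ simple and simply
connected in characteristic $p$. Write $q_0=p^{f_0}$.

First let $r=1$. Then $\ka_S\le f_0(q_0+1)$ for even $q_0$, and
$\ka_S\le f_0(q_0+5)$ for odd $q_0$. By Steinberg's tensor product theorem,
either $q=q_0$ and $d\ge3$, or $q^j=q_0$ with $j\ge2$ and $d\ge2^j$. In the first
case $\pi\ge q_0^2+q_0+1\ge\ka_S$. If $j=2$, then $f_0\le q$, even $f_0\le q-1$
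for odd $q$, and so $\ka_S\le q^3+q^2+q+1\le\pi$. If $j\ge3$, then
$\pi>q_0^{7/3}\ge\ka_S$.

Now let $r\ge2$. A non-trivial irreducible module has dimension at least $2r$,
apart from the natural modules in type $A_r$ and their twists. These are
excluded in the linear case, and have $q=q_0^2$ in the unitary case. Passing to
a subfield of index $j$ raises the lower bound for the dimension to its $j$th
power; see \cite[\S5.4]{KL} for these facts. Hence
$$\pi\ge\pi_0:=(q_0^{2r}-1)/(q_0-1).$$
For $r=2$ the generic class numbers give $\ka_S\le2f_0(q_0^2+2q_0+16)$, which is
at most $\pi_0$ if $q_0\ge5$. For $r\ge3$, \eqref{eq:FG} gives $\ka_S\le\pi_0$
as soon as $q_0^{r-1}\ge27.2\,|\Out(S)|$. This leaves finitely many groups, all
of rank at most $8$. Their class numbers show that $\ka_S\le\pi_0$ except for
$$\PSL_3(4),\quad\PSU_3(4),\quad G_2(3),\quad\Sp_4(4),\quad\Omega_8^+(2),$$
where $\ka_S=120$, $88$, $46$, $108$, $318$ respectively.

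For the first three the actual minimal degrees give $\pi\ge511$, $273$, $1093$.
For the last two, either $d\ge16$, or the module is natural up to an
automorphism of $S$. In the latter case $|X:S|\le2$, so $\ka(X)\le54\le85$ and
$\ka(X)\le106\le255$ respectively.

\subsection{The remaining cases}
Here we use that $\pi\ge2^d-1$.

If $S=\fA_m$ with $m\ge9$, then $d\ge m-2$ by \cite[Prop.~5.3.7]{KL}, and
$\ka_S\le2k(\fS_m)<2^{m-2}$. So we may exclude these groups.

Let $S$ be of Lie type. The Landazuri--Seitz bounds \cite[Thm.~5.3.9]{KL} give
$d\ge(q_0^r-1)/2$, apart from a finite list of groups which all have
$\ka_S<2^{15}$. As $|\Out(S)|\le q_0^r$, we get $\ka_S\le27.2(2d+1)^2$ from
\eqref{eq:FG} outside that list. In either case $\ka_S<2^d$ if $d\ge15$. The
groups with $d\le14$ are listed in \cite{HM}, and those of Lie type have
$\ka_S\le318$. Sporadic groups have $\ka_S\le2\cdot194$, and $\fA_5,\ldots,\fA_8$
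have $\ka_S\le28$. This settles all cases with $d\ge9$.

Let $6\le d\le8$, so that $\pi\ge63$. By \cite{HM} we have $\ka_S\le63$ unless
$S$ is $\PSL_3(4)$, $\PSU_4(3)$ or $\Omega_8^+(2)$. Then $\ka_S\le318$, while
$q\ge3$ and so $\pi\ge364$.

For $d\le5$, by \cite{HM} the group $S$ is one of
$$\fA_5,\ \fA_6,\ \fA_7,\ \PSL_2(7),\ \PSL_2(11),\ M_{11},\ \PSU_4(2),\ \PSL_3(4).$$
For $\PSU_4(2)$ we have $p\ge5$ and $\ka_S=40<156\le\pi$. For $\PSL_3(4)$ we
have $(d,q)=(4,9)$ and $\pi=820$. The other groups have $\ka_S\le28$. If $d=2$,
then $S=\fA_5$ and $q\ge9$, so $\ka_S=10\le\pi$. If $d\ge3$ and $\pi<28$, the
only possibilities are $3.\fA_6<\SL_3(4)$, with $\pi=21$, and
$\fA_6,\fA_7<\GL_4(2)$, with $\pi=15$. There $X$ is $\fA_6$, $\fS_6$ or $\fA_7$,
so $\ka(X)\le14$. This proves Proposition~\ref{prop:simple}. \qed

\section{Affine groups}   \label{sec:affine}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
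We argue by induction on $n$. The case $n=1$ is clear. Below $c_1,c_2,\ldots$
are absolute constants, and $c\ge2$ is chosen large in terms of them.

If $V=V_1\oplus V_2$ is reducible, apply \eqref{eq:Gal} to the normal subgroup
$C_G(V_2)V_1$ of $GV$. If $G$ is imprimitive, with $M$ and $X\le\fS_m$ as in
Proposition~\ref{prop:red}, then $V$ has at least $m$ summands as an $M$-module.
The same argument gives $k(MV)\le c^{n-m}|V|$, and
$k(GV)\le2^{m-1}k(MV)$ by \eqref{eq:Gal} and \eqref{eq:Mar}. So let $G=H$ be
primitive, and use the notation of Section~\ref{ssec:tensor}.

Suppose that $N$ can be chosen of type (II), or of type (I) with components
that are not central quotients of groups $\bG^F$ in characteristic $p$. Then all
subgroups of $X$ have at most $c_1^d$ classes. In type (II) this holds because
$|X|\le2d^2r^{4a^2}$. In type (I) we have $X\le\Aut(S)\wr\fS_t$ with $d=d_1^t$.
Either $|\Aut(S)|\le c_2^{d_1}$, by the Landazuri--Seitz bounds, or
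$\Aut(S)=\fS_m$ with $m\le d_1+2$. In both cases the claim follows from
\eqref{eq:Mar}. As $V\cong W^d$ as a $C$-module, induction gives
$$k(CV)\le|W|^{d-1}k(CW)\le c^{n/d-1}|V|.$$
By \eqref{eq:Gal}, $k(HV)\le c_1^d\,c^{n/d-1}|V|\le c^{n-1}|V|$ if $c\ge c_1^2$.

Otherwise let $E$ be the layer of $H$, possibly trivial. It is a central
quotient of $\bG^F$ for a semisimple simply connected group $\bG$ in
characteristic $p$, and $C_H(A)/AE$ embeds in $\Out(E/Z(E))$. There are at most
$\log_2n$ components, their ranks add up to at most $n$, and their outer
automorphism groups have order polynomially bounded in $n$. Since
$|H:C_H(A)|\le n$, we get $|H:AE|\le c_3^n$.

Every $p'$-element of $\bG^F$ is conjugate into one of at most $c_4^n$ maximal
tori. Its centraliser has at most $c_5^n$ unipotent classes (see
\cite{LP,FG}). Moreover $|C_V(g)|\le|C_V(g_{p'})|$ for all $g$. Therefore
$$k(AEV)\le\sum_g|C_V(g)|\le(c_4c_5)^n\max_T\sum_{x\in T}|C_V(x)|,$$
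where $g$ runs over class representatives of $AE$, and $T$ over the abelian
$p'$-subgroups of $\GL(V)$. Decompose $V$ into irreducible $T$-modules. Each
$C_V(x)$ is one of the at most $2^n$ partial sums, and fewer than or exactly
$|V:V_0|$ elements of $T$ centralise a given partial sum $V_0$. So
$\sum_{x\in T}|C_V(x)|\le2^n|V|$. Altogether $k(HV)\le(2c_3c_4c_5)^n|V|$, which
is at most $c^{n-1}|V|$ for $n\ge2$ and large $c$.
\end{proof}

\end{document}
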